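\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\sH}{\mathsf H}
\newcommand{\hm}{\mathrm{hm}}
\newcommand{\cor}[1]{\langle #1\rangle}
\newcommand{\no}[1]{{:}#1{:}}

\title[Ising bosonization on Riemann surfaces]{Bosonization of the critical Ising model on compact Riemann surfaces}
\author{Claude}
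\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that correlations of spins, disorders, energies and fermions in the critical Ising model have scaling limits on every compact Riemann surface, closed or with wired and free boundary arcs, and that the limits satisfy bosonization identities with the compactified Gaussian free field. This gives theta function formulae for the spin correlations in arbitrary genus. Such results were known for planar domains and for tori.

No genericity of the surface is assumed. Fermionic zero modes are handled by passing to the limit in all multi-fermion correlations at once, and the normalization is fixed by a pair of correlation inequalities.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bosonization predicts that two independent copies of the critical Ising model are described by a free bosonic field. In the physics literature it gave explicit Ising correlations in the plane and on a torus \cite{DSZ}, and it was developed on Riemann surfaces of any genus in \cite{ABMNV,VV,DVV}.

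In planar domains the prediction is a theorem. Chelkak, Hongler and Izyurov \cite{CHI1,CHI2} proved that the correlations of primary fields have scaling limits. Bayraktaroglu, Izyurov, Virtanen and Webb \cite{BIVW} showed that, in finitely connected domains with wired and free boundary arcs, the squares of these limits are correlations of a compactified free field. They expected the same to hold on general Riemann surfaces.

Beyond the plane, energy correlations on flat tori were treated in \cite{IKT}, and spin correlations by Bayraktaroglu and Izyurov \cite{BI}. The latter paper carries out the relevant degeneration of Szeg\H o kernels in any genus, but proves convergence only in genus one. It points out two obstacles in higher genus: the lattice must have conical singularities, and the fermionic boundary value problem can degenerate. In genus two, Costa-Santos and McCoy \cite{CM} observed numerically that ratios of the Pfaffians making up the partition function tend to ratios of theta constants; see also \cite{Cim}. For dimers, a result of this type was proved by Basok \cite{Basok} on generic marked surfaces.

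The goal of this article is to prove both convergence and bosonization on all compact Riemann surfaces, for all the fields and boundary conditions in the main theorem of \cite{BIVW}. In other directions, we mention the exact lattice bosonization of \cite{Dub}, the near-critical bosonization of \cite{PVW}, and the coupling of the magnetization field with the free field in \cite{AHL}.

\subsection{The setup and the main results}

A \emph{rectangular surface} is a compact connected oriented surface $M$ glued from finitely many Euclidean rectangles. Their sides are cut into segments, and some segments are identified in pairs by isometries. Each remaining segment is declared \emph{wired} or \emph{free}. The \emph{singular points} are the cone points, the corners of $\pa M$, and the points where the boundary condition changes. We write $M^\circ$ for the interior of $M$ without the singular points.

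Every compact Riemann surface with finitely many marked boundary arcs is conformally equivalent to a rectangular one. Indeed, take the flat metric of a non-zero quadratic differential that has at most simple poles and is real on the boundary, and cut along finitely many horizontal and vertical segments. Let $\widehat M$ be the closed surface obtained by capping the boundary components with discs, let $p$ be its genus, and put $\sH=H_1(\widehat M,\Z_2)$.

Let $M^\delta$ be glued by the same pattern, from segments whose lengths lie in $\sqrt2\delta\Z$ and converge to those of $M$ as $\delta\to0$. Such lengths exist because the gluing constraints are linear with integer coefficients. We identify $M^\delta$ with $M$ by piecewise linear maps tending to an isometry, and use flat coordinates at all marked points. Tile $M^\delta$ by squares of side $\sqrt2\delta$, and merge all wired vertices of each boundary component into one vertex. The resulting graph is embedded in $\widehat M$, and each maximal free arc bounds a face. We consider the Ising model on this graph at $\beta=\frac12\log(1+\sqrt2)$.

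For an edge $e$, let $\sigma_e$ be the product of the spins at its ends. For a set $\gamma$ of dual edges, let $\mu_\gamma=\exp(-2\beta\sum_{e^*\in\gamma}\sigma_e)$. A \emph{corner} $c=(v,u)$ is a vertex together with an incident face, and $\eta_c=e^{i\pi/4}((u-v)/\delta)^{-1/2}$. As in \cite{CHI2}, the normalized lattice spin, disorder, energy and fermion are
\[
\frac{\sigma_v}{C_\sigma\delta^{1/8}},\qquad \frac{\mu_u}{C_\sigma\delta^{1/8}},\qquad \frac{\pi}{2\delta}(\sqrt2\sigma_e-1),\qquad \Big(\frac{\pi}{2\delta}\Big)^{1/2}\sigma_v\mu_u,
\]
where $C_\sigma=2^{1/6}e^{\frac32\zeta'(-1)}$. Let $\cO^\delta$ be a product of such fields, containing an even number of factors $\sigma_v$ and an even number of factors $\mu_u$, those in the fermions included. Choose $\gamma$ whose boundary modulo $2$ consists of the faces $u$, and let $\E_\gamma[\cO^\delta]$ be the expectation with $\prod\mu_u$ read as $\mu_\gamma$. Signs are fixed as in Section \ref{sec:sectors}. Up to sign there are $2^{2p}$ such expectations, one for each \emph{twist} $\gamma+a$ with $a\in\sH$. We put
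\[
Z^\delta=\Big(\sum_{a\in\sH}\E[\mu_a]^2\Big)^{1/2}\in[1,2^p].
\]

On the bosonic side, $h=\varphi+\xi$ is the compactified free field, defined in Section \ref{sec:boson}. In the notation of \cite{BIVW}, $h=\sqrt2\Phi$. The fields correspond as follows:
\[
\begin{array}{c|ccccc}
\cO&\sigma&\mu&\varepsilon&\psi&\psi^\star\\\hline
\hat\cO&\sqrt2\,\no{\cos\frac h2}&\sqrt2\,\no{\sin\frac h2}&-\no{\pa h\,\bar\pa h}&2i\pa h&-2i\bar\pa h
\end{array}
\]

\begin{thm}\label{th:main}
Let $M$ be a rectangular surface, with or without boundary. There are conformally covariant functions $\cor{\cO}_\gamma$, where $\cO$ is a product of fields $\sigma,\mu,\varepsilon,\psi,\psi^\star$ obeying the above parity conditions, such that
\begin{equation}\label{eq:conv}
\E_\gamma[\cO^\delta]/Z^\delta=\cor{\cO}_\gamma+o(1)
\end{equation}
locally uniformly over distinct marked points in $M^\circ$. Here a lattice fermion at $c$ is replaced on the right by $\frac12(\bar\eta_c\psi+\eta_c\psi^\star)$. Moreover,
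\begin{equation}\label{eq:main}
\sum_{a\in\sH}\cor{\cO}_{\gamma+a}^2=\cor{\hat\cO}.
\end{equation}
\end{thm}

Taking $\cO=1$ shows that $Z^\delta$ converges, so the expectations $\E_\gamma[\cO^\delta]$ converge as well. For a planar domain, $\sH=0$ and $Z^\delta=1$, and \eqref{eq:main} is the identity of \cite[Theorem 1.1]{BIVW}.

We also compute the correlations individually. The bosonic expectation splits as $\cor{\cdot}=\sum_q\cor{\cdot}_q$, where $q$ runs over the $2^{2p}$ spin structures. After an orthogonal change of basis from twists to spin structures, we prove \eqref{eq:main} term by term. For spins this gives the following.

\begin{thm}\label{th:spin}
Let $n\ge2$ be even and $V=(v_1,\dots,v_n)$. There are real-analytic functions $y_q(V)$, obtained from one another by continuation in $V$, such that $y_q(V)^2=\cor{\prod_j\sqrt2\,\no{\cos\frac12h(v_j)}}_q$ and
\begin{equation}\label{eq:spin}
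(C_\sigma\delta^{1/8})^{-n}\,\E[\sigma_{v_1}\cdots\sigma_{v_n}]\longrightarrow\frac{\sum_qy_q(V)}{\sum_qy_q(\emptyset)},
\end{equation}
where $y_q(\emptyset)=\lim_{v_1\to v_2}|v_1-v_2|^{1/4}y_q(v_1,v_2)$. If $M$ has no free arcs, then all $y_q$ are non-negative. If $M$ is closed, the limit equals
\begin{equation}\label{eq:closed}
\frac{\displaystyle\sum_q\Big(2^{-n/2}\sum_{s}\big|\theta[q]\big(\tfrac12\textstyle\sum_js_j\cU(v_j)\big)\big|^2\displaystyle\prod_{i<j}|E(v_i,v_j)|^{s_is_j/2}\Big)^{1/2}}{\sum_q|\theta[q](0)|}.
\end{equation}
Here $s\in\{\pm1\}^n$ with $\sum_js_j=0$, $\theta[q]$ are the theta functions with half-integer characteristics, $\cU$ is the Abel map, and $E$ is the prime form.
\end{thm}

The proof also shows that on a closed surface the $2^{2p}$ signed partition functions become proportional to $|\theta[q](0)|$, as observed in \cite{CM}. We work only with the square lattice and polygonal boundaries, and we do not treat mixed plus and minus boundary conditions.

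\subsection{Outline of the proof}

For a fixed spin structure and fixed spins, we consider together the correlations with any even number of fermions. Their limits satisfy linear Ward identities, whose solution is unique up to a scalar even when there are zero modes (Section \ref{sec:ward}). For two copies of the model, an explicit solution in theta functions is identified with the free field in Section \ref{sec:theta}. The Hejhal--Fay identity, on which \cite{BIVW,BI} rely, is not needed.

Section \ref{sec:lattice} sets up the lattice observables, and Section \ref{sec:limit} proves convergence up to normalization. The local analysis there follows \cite{CS,CHI1,CHI2}. A maximum principle valid on any graph, see \cite{Che}, takes care of the cone points. As in \cite{BI}, different spin structures are compared by moving a spin around a handle. In Section \ref{sec:end} we fix the normalization by squeezing a correlation between those with two extra spins and with two extra disorders.

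\section{Bosonic correlations and Ward identities}\label{sec:ward}

\subsection{The compactified free field}\label{sec:boson}

Let $G(z,w)=-\log|z-w|+g(z,w)$ be the Dirichlet Green's function of $M$, and let $\varphi$ be the Gaussian field with covariance $2G$. If $M$ is closed, we use the Green's function of any smooth conformal metric and add to $\varphi$ an independent constant, uniform in $[0,4\pi)$. Normal ordering is defined by
\[
\E\prod_j\no{e^{ia_j\varphi(v_j)}}=\exp\Big(-2\sum_{i<j}a_ia_jG(v_i,v_j)-\sum_ja_j^2g(v_j,v_j)\Big).
\]
In the closed case we only use this when $\sum a_j=0$. Otherwise our exponentials average to zero because of the uniform constant. Derivatives of $\varphi$ are inserted by Wick's rule, and $\no{\pa h\,\bar\pa h}(z)=\lim_{w\to z}\pa h(z)\bar\pa h(w)$.

An \emph{instanton} is a multivalued harmonic function $\xi$ with increments in $2\pi\Z$ along loops, which is single-valued and bounded near each boundary component. It takes a single value in $2\pi\Z$ on the wired part of each component, and a value in $\pi+2\pi\Z$ on each free arc. It jumps by $\pm\pi$ where the boundary condition changes. It equals $\xi_0$ on a base arc, which is wired, with $\xi_0=0$, unless all of $\pa M$ is free, in which case $\xi_0=\pi$. If $M$ is closed, $\xi$ equals $\xi_0=0$ at a base point.

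Let $S(\xi)=\frac1{8\pi}\int_M|\nabla\xi|^2$, with the divergence at the jumps subtracted; it is the same for all $\xi$. Let $[\xi]\in\sH$ be the class dual to the increments of $\xi/2\pi$ modulo $2$. A \emph{quadratic form} is a map $q:\sH\to\Z_2$ with $q(a+b)=q(a)+q(b)+a\cdot b$. We define
\[
\cor{\hat\cO}_q=\frac{\sum_\xi(-1)^{q([\xi])}e^{-S(\xi)}\,\E\,\hat\cO(\varphi+\xi)}{2^{2p}\sum_{\xi:[\xi]=0}e^{-S(\xi)}},\qquad\cor{\hat\cO}=\sum_q\cor{\hat\cO}_q .
\]
Thus $\cor{\cdot}$ is the normalized expectation over the instantons with increments in $4\pi\Z$. The values $\xi(v_j)$ are defined by continuation along disjoint paths $\rho_j$ from the base arc or point. Moving $v_j$ along a loop $a$ turns $\cor{\prod\no{\cos\frac12h(v_j)}}_q$ into the same expression with $q(x)$ replaced by $q(x)+a\cdot x$. All quadratic forms arise in this way.

\subsection{Admissible spinors}

Let $V$ consist of an even number $n\geq0$ of points of $M^\circ$. Fix a spin structure on $\widehat M\setminus V$ that is \emph{ramified} at each point of $V$, i.e., does not extend to it. Cutting along the $\rho_j$ identifies such structures with spin structures on $\widehat M$, hence with quadratic forms $q$ \cite{Joh}. Here $q(\ell)=0$ for a simple loop $\ell$ if the spin structure along $\ell$ is the one that bounds a disc.

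A meromorphic spinor $f\,dz^{1/2}$ on $M\setminus V$, with poles only in $M^\circ$, is \emph{real admissible} if the following hold.
\begin{enumerate}
\item[(A1)] Along the positively oriented boundary, $f^2dz\ge0$ on wired arcs and $f^2dz\le0$ on free arcs.
\item[(A2)] Near $v\in V$, $f=ae^{i\pi/4}(z-v)^{-1/2}+O(|z-v|^{1/2})$ with $a\in\R$.
\item[(A3)] Call a free arc \emph{proper} if it is not a whole boundary component. In a coordinate $t$ mapping a neighbourhood of a proper free arc into the upper half-plane and the arc onto $[-1,1]$, the spinor is $\tilde f(t)(t^2-1)^{-1/2}dt^{1/2}$, with $\tilde f$ holomorphic near $[-1,1]$ and $\tilde f(1)+\tilde f(-1)=0$.
\end{enumerate}
These are the conditions of \cite{CHI2}. Let $\Sigma=M\cup M^\star$ be the double of $M$, a disjoint union if $M$ is closed, and let $z\mapsto z^\star$ be the reflection. A real admissible $f$ extends to $\Sigma$ by $\bar f$. Complex linear combinations of such extensions are called \emph{admissible}. For these, (A2) says that the leading terms at $v$ and $v^\star$ are $ae^{i\pi/4}(z-v)^{-1/2}$ and $ae^{-i\pi/4}(\bar z-\bar v)^{-1/2}$, with the same complex $a$.

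The product of two admissible spinors is a meromorphic differential on $\Sigma$. Its residues at $v$ and $v^\star$ cancel, and so do those at the two ends of a proper free arc. Let $\cK$ be the space of admissible spinors without poles. The number of zeros of such a differential is bounded in terms of $n$ and $M$. Hence $d=\dim\cK\le d_0$, with $d_0$ independent of $V$ and $q$.

\begin{defn}
A \emph{Ward system} is a sequence $\cY=(\cY_k)$, $k=0,2,4,\dots$, where $\cY_k(z_1,\dots,z_k)$ is antisymmetric and defined for distinct points of $\Sigma$ lying over $M^\circ\setminus V$. In $z_1$ it is an admissible spinor whose only poles are simple ones at $z_2,\dots,z_k$, with
\[
\cY_k(z_1,z_2,z_3,\dots)=\frac{2}{z_1-z_2}\,\cY_{k-2}(z_3,\dots)+O(1).
\]
In a \emph{doubled} Ward system each variable also carries one of two flavours, $\psi$ or $\tilde\psi$, and poles occur only between equal flavours.
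\end{defn}

We think of a variable $z\in M$ as the field $\psi_z$, and of $z^\star$ as $\psi^\star_z$. If $\cY$ is a Ward system, then $\cY\otimes\cY$, with the usual signs for reordering, is a doubled one.

\begin{lem}\label{lem:unique}
Ward systems form a space of dimension at most one, and so do doubled Ward systems. The lowest non-zero component of a non-zero Ward system has degree $d$ and spans $\Lambda^d\cK$.
\end{lem}

\begin{proof}
Let $\cY_k$ be the lowest non-zero component. It has no poles, so $\cY_k\in\Lambda^k\cK$. For $f\in\cK$, the residue theorem for $f(z)\cY_{k+2}(z,z_1,\dots,z_{k+1})$ gives $f\wedge\cY_k=0$. As $f$ is arbitrary, $k=d$. So $\cY\mapsto\cY_d\in\Lambda^d\cK$ is injective. In the doubled case, replace $\cK$ by $\cK\oplus\cK$.
\end{proof}

A Ward system defines correlations $\cY(\cO)$ of all the fields. The points of $V$ carry the spins and the disorders, and we use the rules
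\begin{equation}\label{eq:fusion}
\psi_z\sigma_v\sim e^{i\pi/4}(z-v)^{-1/2}\mu_v\quad(z\to v),\qquad\varepsilon_z=\tfrac i2\psi_z\psi^\star_z .
\end{equation}

Take a coordinate centred at $v\in V$, and let a dot stand for the remaining variables. The function $(zw)^{1/2}\cY(z,w,\cdot)-\frac{z+w}{z-w}\cY(\cdot)$ is holomorphic near $(0,0)$ and antisymmetric. Therefore
\begin{equation}\label{eq:b}
(zw)^{1/2}\cY(z,w,\cdot)=\frac{z+w}{z-w}\,\cY(\cdot)+(z-w)\,b(\cdot)+O(|z|^2+|w|^2).
\end{equation}
A family of Ward systems that is $C^1$ in $V$ is called \emph{horizontal} if $4\pa_v\cY=b$ for all $v\in V$, and the same relation holds at $v^\star$ with $\bar\pa_v$. For doubled systems, $b$ is replaced by the sum of the coefficients for the two flavours. If $\cY$ is horizontal, so is $\cY\otimes\cY$.

\section{Solving the Ward identities with theta functions}\label{sec:theta}

We use the standard properties of theta functions and of the prime form $E(z,w)$ \cite{Fay}. In particular, $E$ is antisymmetric and $E(z,w)=(z-w)(1+O((z-w)^2))$.

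\subsection{The formula}

Suppose first that $\pa M\ne\emptyset$. We introduce disjoint arcs $\ell_j\subset\Sigma$, running from $x_j^-$ to $x_j^+$. For $j\le n$, let $\ell_j=\rho_j-\rho_j^\star$ run from $v_j^\star$ to $v_j$. The $\ell_j$ with $j>n$ are the proper free arcs, positively oriented.

For $j\le n$, we may choose $\rho_j$ and a coordinate $t$ so that $\ell_j=[-1,1]$ and the reflection is $t\mapsto-\bar t$. Write a spinor satisfying (A1) as $\tilde f(t)(t^2-1)^{-1/2}dt^{1/2}$. If the base arc is wired, (A1) gives $\tilde f(-\bar t)=-i\overline{\tilde f(t)}$; if it is free, the sign is opposite. Condition (A2) says $e^{-i\pi/4}\tilde f(1)\in\R$. So it takes the same form as (A3):
\begin{equation}\label{eq:pair}
\tilde f(1)+e^{-i\xi_0}\tilde f(-1)=0.
\end{equation}

Glue the spin structures of $M$ and $M^\star$ by the free reflection rule along entirely free components, and by the wired rule along the others. Admissible spinors are sections of the resulting spin structure on $\Sigma$ that change sign across the arcs $\ell_j$.

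Choose in $M$ handle cycles $a_i,b_i$, $i\le p$, and paths $\gamma_j$ from the base arc to the other boundary components. They are to avoid the $\rho_j$, and $\gamma_j$ ends on a wired arc when possible. A symplectic homology basis of $\Sigma$ is given by the following pairs $(\mathsf A,\mathsf B)$:
\[
(a_i-a_i^\star,\ b_i),\qquad(b_i-b_i^\star,\ -a_i^\star),\qquad(\gamma_j-\gamma_j^\star,\ j\text{-th boundary curve}).
\]
The quadratic form of our spin structure takes the values $(0,q(b_i))$ and $(0,q(a_i))$ on the first two pairs. On the third it is $(0,0)$ if the two ends of $\gamma_j$ have the same reflection rule, and $(1,0)$ otherwise. Indeed, in a flat strip two reflections with the same rule give an antiperiodic, that is bounding, spinor.

The characteristic of the spin structure is $(\alpha,\alpha')$, where $2\alpha$ and $2\alpha'$ are these values on the $\mathsf A$- and $\mathsf B$-cycles; see \cite[Section 3.3]{BIVW}. We normalize holomorphic differentials to have $\mathsf A$-periods $\delta_{ij}$, write $\tau$ for the period matrix, and put
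\[
\Theta(D)=\sum_{m\in\Z^{\dim\tau}+\alpha}\exp\big(\pi i\,m\cdot\tau m+2\pi i\,m\cdot(\cU(D)+\alpha')\big)
\]
for a divisor $D$ of degree zero with real coefficients. Finally, let
\[
R_j(z)=\Big(\frac{E(z,x_j^+)}{E(z,x_j^-)}\Big)^{1/2},\qquad\omega_j=d\log R_j^2,\qquad L_{ij}=L_{ji}=\int_{\ell_i}\omega_j\quad(i\ne j).
\]

If $M$ is closed, there are only the pairs $(x_j^+,x_j^-)=(v_j,v_j^\star)$, and we use the following conventions. We put $E(z^\star,w^\star)=\overline{E(z,w)}$ and $E(z,w^\star)=-E(w^\star,z)=i$. We take $R_j(z^\star)=1/\overline{R_j(z)}$ and $L_{ij}=2\log|E(v_i,v_j)|$. For divisors $D,D'$ on $M$, we put
\[
\Theta(D-D'^\star)=\theta[q](\cU(D))\,\overline{\theta[q](\cU(D'))}
\]
if both have degree zero, and $\Theta(D-D'^\star)=0$ otherwise. In both cases,
\begin{equation}\label{eq:R}
R_j(z)^2=\frac{E(x_j^+,z)}{E(x_j^-,z)},\qquad\frac{R_i(x_j^+)}{R_i(x_j^-)}=e^{L_{ij}/2}.
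\end{equation}

Use the flavours $\Psi=\frac12(\psi+i\tilde\psi)$ and $\bar\Psi=\frac12(\psi-i\tilde\psi)$. In this basis the only pole is $\Psi_z\bar\Psi_w\sim(z-w)^{-1}$. Let $\cB_q=\cB_q(V;\cdot)$ vanish unless there are equally many $\Psi$ and $\bar\Psi$, and let its value on $\Psi_{z_1}\bar\Psi_{w_1}\cdots\Psi_{z_k}\bar\Psi_{w_k}$ be
\begin{multline}\label{eq:B}
c_q\prod_{j\le n}\frac{|E(v_j,v_j^\star)|^{-1/4}}{\sqrt2}\cdot\frac{\prod_{i<i'}E(z_i,z_{i'})E(w_{i'},w_i)}{\prod_{i,i'}E(z_i,w_{i'})}\sum_{s}e^{\frac i2\xi_0(s_1+\dots+s_n)}\\
\times\Theta\Big(\sum_i(z_i-w_i)+\sum_j\frac{s_j}2(x_j^+-x_j^-)\Big)\prod_{j<j'}e^{s_js_{j'}L_{jj'}/4}\prod_{i,j}\Big(\frac{R_j(z_i)}{R_j(w_i)}\Big)^{s_j}.
\end{multline}
There is one sign $s_j=\pm1$ for each pair $x_j^\pm$, and $c_q\ne0$ is a constant chosen below. This is the chiral vertex operator formula of \cite{VV} on $\Sigma$.

\begin{prop}\label{pr:ward}
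The family $\cB_q$ is a horizontal family of doubled Ward systems, and $\cB_q(V;\cdot)\neq0$ for every $V$.
\end{prop}

\begin{proof}
Antisymmetry and the poles are read off from the prime forms. The quasi-periodicities of $\Theta$ and $E$ cancel, leaving a spinor of the required spin structure in each variable.

To check the conditions at $x_j^\pm$, write \eqref{eq:B} as $A_+(z_1)R_j(z_1)+A_-(z_1)R_j(z_1)^{-1}$ according to the value of $s_j$. Leave out the factors $e^{\pm i\xi_0/2}$ for the moment. Then $A_-(x_j^+)=A_+(x_j^-)$. Indeed, in both expressions $z_1$ and the $j$-th pair contribute $\frac12(x_j^++x_j^-)$ to the divisor, and the other factors agree by \eqref{eq:R}.

If $M$ is closed, this is (A2), because $R_j(z)^{-1}\sim e^{i\pi/4}(z-v_j)^{-1/2}$. Otherwise, use the coordinate $t$ along $\ell_j$. The function $e(t,t')=E(t,t')/(t-t')$ is symmetric, non-vanishing, and equal to $1$ on the diagonal. Hence
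\[
\tilde f(1)=2A_-(x_j^+)\,e(1,-1)^{1/2},\qquad\tilde f(-1)=-2A_+(x_j^-)\,e(1,-1)^{1/2}.
\]
Restoring the factors $e^{\pm i\xi_0/2}$ gives \eqref{eq:pair} and (A3). The computation for $w_1$ is the same.

For non-vanishing, take $k$ large, send $z_j\to x_j^+$ for every pair, and keep the most singular coefficient. Only the term with all $s_j=-1$ remains. It is a product of prime forms and a value of $\Theta$, and it is non-zero for generic positions of the other points by Jacobi inversion. In the closed case, we distribute these points so that the degree vanishes on each component.

For horizontality, expand $\Theta$ into its series, and let $T$ be one term of \eqref{eq:B}. Take a coordinate centred at $v=v_j$, and put $s=s_j$. Inserting $\Psi_z\bar\Psi_w$ near $v$ multiplies $T$ by $(z/w)^{s/2}e^{\Lambda(z)-\Lambda(w)}/E(z,w)$. Here, up to a constant,
\[
\Lambda(z)=2\pi i\,m\cdot\cU(z)+\frac s2\log\frac{E(z,v)}{z}+\sum_{x\ne v}a_x\log E(z,x),
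\]
and $\sum a_xx$ is the divisor in $T$. The dependence of $T$ on $v$ gives $\pa_v\log T=\frac s2\Lambda'(0)$. Consequently, inside this term,
\begin{equation}\label{eq:local}
(zw)^{1/2}\Psi_z\bar\Psi_w=\frac{z+w}{2(z-w)}+\frac s2+\frac{z+w}2\Lambda'(0)+(z-w)\pa_v\log T+O(|z|^2+|w|^2).
\end{equation}
Since $\psi_z\psi_w+\tilde\psi_z\tilde\psi_w=2(\Psi_z\bar\Psi_w-\Psi_w\bar\Psi_z)$, the sum of the two coefficients $b$ is $4\pa_v\cB_q$. The same argument applies at $v^\star$.
\end{proof}

\subsection{Identification with the free field}

\begin{lem}\label{lem:gff}
For a suitable $c_q$ independent of $n$ and $V$, the component of $\cB_q$ without fermions equals $\cor{\prod_j\sqrt2\,\no{\cos\frac12h(v_j)}}_q$. Insertions of $J(z)=\lim_{w\to z}(\Psi_z\bar\Psi_w-\frac1{z-w})$ correspond to $i\pa h(z)$, and insertions of $J(z^\star)$ to $-i\bar\pa h(z)$.
\end{lem}

\begin{proof}
For $j\le n$, replace $s_j/2$ by a real number $a_j$, and the power $-\frac14$ by $-a_j^2$. In the closed case assume $\sum a_j=0$. We show that the resulting expression with $k=0$ is a constant multiple of $\cor{\prod\no{e^{ia_jh(v_j)}}}_q$.

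Let $\pa M\ne\emptyset$; the computation extends that of \cite[Section 4.4]{BIVW}. Let $\nu_m$ be the holomorphic differential with $\mathsf A$-periods $m$. The $\mathsf A$-cycles change sign under the reflection. Hence, integrating from the base arc,
\[
\xi_m=4\pi\re\!\int\nu_m,\qquad G(\cdot,v_j)=-\re\!\int\omega_j,\qquad\hm_l=\frac1\pi\im\!\int\omega_l
\]
for $j\le n<l$. Here $\xi_m$ is constant on boundary components and has increments $2\pi m$ along $a_i,b_i,\gamma_j$, and $\hm_l$ is the harmonic measure of $\ell_l$. By the values of $\alpha$ found above, $(m,(s_l)_{l>n})\mapsto\xi_0+\xi_m+\pi\sum_ls_l\hm_l$ is a bijection onto the instantons.

The bilinear relations give $\pi\,m\cdot\im\tau\,m=S(\xi_m)$. The real parts of the $\mathsf B$-periods of $\nu_m$ give $m\cdot\re\tau\,m=\sum_im_{a_i}m_{b_i}$. Thus
\[
e^{\pi i\,m\cdot\tau m+2\pi i\,m\cdot\alpha'}=(-1)^{q([\xi_m])}e^{-S(\xi_m)}.
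\]
Write $(\cdot,\cdot)$ for the Dirichlet form. Symmetry and Green's formula give, for $i,j\le n<l,l'$,
\begin{gather*}
2\pi i\int_{\ell_j}\nu_m=i\xi_m(v_j),\qquad2\pi i\int_{\ell_l}\nu_m=-\tfrac12(\xi_m,\hm_l),\\
L_{ij}=-2G(v_i,v_j),\qquad L_{jl}=2\pi i\,\hm_l(v_j),\qquad L_{ll'}=-\pi(\hm_l,\hm_{l'}).
\end{gather*}
Letting $v_i\to v_j$ in $L_{ij}$ shows that $|E(v_j,v_j^\star)|=e^{g(v_j,v_j)}$. Substituting, we find that the term indexed by $(m,(s_l))$ is a constant multiple of the contribution of the corresponding instanton.

Let $M$ be closed. Write $\tau=\tau_1+i\tau_2$ and $x=x_1+ix_2=\sum a_j\cU(v_j)$. In the double series for $|\theta[q](x)|^2$, fix the difference $m$ of the two indices and apply Poisson summation to their half-sum, as in \cite{ABMNV}. With $\tilde m=m'-\tau_1m$, this gives
\begin{multline}\label{eq:poisson}
(\det2\tau_2)^{1/2}e^{-2\pi x_2\cdot\tau_2^{-1}x_2}|\theta[q](x)|^2\\
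=\sum_{m,m'\in\Z^p}(-1)^{m\cdot m'+2\alpha\cdot m'+2\alpha'\cdot m}e^{-\frac\pi2(m\cdot\tau_2m+\tilde m\cdot\tau_2^{-1}\tilde m)}e^{2\pi i(m\cdot x_1+\tilde m\cdot\tau_2^{-1}x_2)}.
\end{multline}
The summand is $(-1)^{q([\xi])}e^{-S(\xi)}e^{i\sum a_j\xi(v_j)}$ for the instanton with periods $2\pi m$ and $2\pi m'$. Up to a sum of functions of one variable,
\[
G(z,w)=-\log|E(z,w)|+\pi\,\im(\cU(z)-\cU(w))\cdot\tau_2^{-1}\im(\cU(z)-\cU(w)).
\]
So the Gaussian factor is $e^{2\pi x_2\cdot\tau_2^{-1}x_2}\prod_{i<j}|E(v_i,v_j)|^{2a_ia_j}$, and the claim follows, with $c_q$ independent of $q$.

Summing over $a_j=\pm\frac12$ proves the first assertion. For the second, add charges $a$ and $-a$ at new points $z$ and $w$, and apply $\pa_a\pa_z$ at $a=0$. On the bosonic side this inserts $i\pa h(z)$. In each term of the theta series it inserts the derivative in $z$ of the exponent linear in $a$, and two such insertions are contracted by $\pa_z\pa_{z'}\log E(z,z')$. This is exactly the effect of $J(z)$ in \eqref{eq:B}. For $\bar\pa_z$ the sign is opposite, since $z^\star$ carries the charge $-a$.
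\end{proof}

\begin{prop}\label{pr:square}
If $\cY\otimes\cY=\cB_q$, then $\cY(\cO)^2=\cor{\hat\cO}_q$ for every product $\cO$ of primary fields whose spins and disorders are at the points of $V$.
\end{prop}

\begin{proof}
We have $-i\psi_z\tilde\psi_z=2J(z)$. For even $k$, reordering the fermions in $\prod_{j\le k}(-i\psi_{z_j}\tilde\psi_{z_j})$ gives $\cY(z_1,\dots,z_k)^2$. Lemma \ref{lem:gff} now gives the claim for spins and fermions. By \eqref{eq:fusion}, an energy contributes $-\frac14(2i\pa h)(-2i\bar\pa h)=-\no{\pa h\,\bar\pa h}$. For disorders, compare the square of \eqref{eq:fusion} with $2i\pa h(z)\no{\cos\frac12h(v)}\sim\frac{i}{z-v}\no{\sin\frac12h(v)}$.
\end{proof}

We also need to merge two extra points $v,v'$, joined to the base by parallel paths. Let $\cB_q^{\sigma\sigma}=\cB_q(V\cup\{v,v'\};\cdot)$, and let $\cB_q^{\mu\mu}$ be obtained from it by turning both spins into disorders in both copies. By the term $s/2$ in \eqref{eq:local}, this multiplies each term of \eqref{eq:B} by $-ss'$, where $s,s'$ are the signs at $v,v'$. As $r=|v-v'|\to0$, the two terms with $s=-s'$ are of order $r^{-1/2}$ and the others tend to zero. Thus, locally uniformly in the other variables,
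\begin{equation}\label{eq:merge}
r^{1/2}\cB_q^{\sigma\sigma}\to\cB_q(V;\cdot),\qquad r^{1/2}\cB_q^{\mu\mu}\to\cB_q(V;\cdot).
\end{equation}
In particular, $\cor{\prod\no{\cos\frac12h(v_j)}}$ and $\cor{\prod\no{\sin\frac12h(v_j)}}$ are positive when the points are grouped in sufficiently close pairs.

\section{Lattice observables}\label{sec:lattice}

\subsection{Spin structures on the lattice}\label{sec:sectors}

We use the order-disorder formalism of \cite{KC}; see also \cite{CCK,CHI2,BI}. Let $A$ be an even set of vertices and $B$ an even set of faces. Let $\mathcal W$ be the real vector space spanned by symbols $[\gamma]$ with $\pa\gamma=B$, subject to
\[
[\gamma+\pa S]=(-1)^{|A\cap S|}[\gamma].
\]
Here $S$ is a set of vertices and $\pa S$ is the set of dual edges surrounding it. The symbols $[\gamma+a]$, $a\in\sH$, form a basis, which we declare orthonormal. Flipping the spins in $S$ shows that $[\gamma]\mapsto\E[\sigma_A\mu_\gamma]$ is a well-defined linear functional on $\mathcal W$.

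When a disorder moves along a dual edge, we add that edge to $\gamma$. When a spin crosses $\gamma$, we change the sign. These rules define an orthogonal parallel transport. It depends only on the homotopy class of the motion, as long as no spin collides with a disorder.

Now let $A$ and $B$ come from a set $V$ of spins and from fermions at corners $c_1,\dots,c_k$, with $|V|$ and $k$ even. For a simple loop $\ell$ avoiding them, put
\[
U_\ell[\gamma]=(-1)^{\ell\cdot\gamma}[\gamma+\ell].
\]
These operators are commuting orthogonal involutions. Those attached to a basis of $\sH$ generate a group that permutes the lines $\R[\gamma+a]$ simply transitively. Hence $\mathcal W$ is the orthogonal sum of $2^{2p}$ common eigenlines, which we call \emph{sectors}. A unit vector of a sector has all coordinates $\pm2^{-p}$. Dragging $\ell$ across a spin changes the sign of $U_\ell$, and dragging it across a fermion does not. So the transport respects the decomposition.

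The monodromies follow by counting how often spins cross $\gamma$.
\begin{itemize}
\item Rotating a fermion by $2\pi$, or moving it around a spin, acts by $-1$. Exchanging two fermions acts by $-1$, and moving one around another acts trivially.
\item Moving a fermion along $\ell$ acts by $\pm U_\ell$, with the same sign in all sectors.
\item Moving a spin along a loop $a$ multiplies the eigenvalue of $U_\ell$ by $(-1)^{a\cdot\ell}$.
\end{itemize}
A corner has a direction $u-v$, so it is a point of the unit tangent bundle. By the first two items, each sector defines a spin structure on $\widehat M\setminus V$ ramified at $V$, and each such structure occurs once. We label the sectors by the corresponding forms $q$. By the third item, moving a spin permutes the sectors transitively.

Let $Y_q(V;c_1,\dots,c_k)$ be the value of our functional on a unit vector of the sector $q$. For $k=0$ we take the vector with a positive coordinate at $[\emptyset]$, so that
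\begin{equation}\label{eq:sum}
\E[\sigma_V]=2^{-p}\sum_qY_q(V).
\end{equation}
For $k\ge2$ we create a pair of fermions at one corner, with the sign given in \eqref{eq:contact} below, and then transport. The result is antisymmetric. It is a spinor in each corner, the sheet being recorded by the choice of $\eta_c$. A disorder is a spin with a fermion next to it, and $\sigma_e$ is a product of two neighbouring fermions. So the $Y_q$ encode all the correlations $\E_{\gamma+a}[\cO^\delta]$ and fix their signs, and the two families differ by an orthogonal matrix.

\subsection{Discrete holomorphicity}

Each edge $e$ is surrounded by four corners, which form a \emph{quad}. Since $e^{\mp2\beta\sigma_e}=\sqrt2\mp\sigma_e$, the values of $X=Y_q(V;\cdot,c_2,\dots)$ transported around a quad satisfy
\begin{equation}\label{eq:prop}
X_{j-1}+X_{j+1}=\sqrt2X_j,\qquad X_{j+4}=-X_j .
\end{equation}
We call a real spinor satisfying \eqref{eq:prop} a \emph{solution}. Its values around a vertex or a face are antiperiodic, unless it is \emph{ramified} there, in which case they are periodic. In a flat chart, \eqref{eq:prop} means that
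\[
X(c)=(2\delta/\pi)^{1/2}\re(\bar\eta_cF(e))
\]
for a complex-valued function $F$ on edges, called s-holomorphic.

A second fermion at $c_0=(v,u)$ ramifies $X$ at both $v$ and $u$. Equivalently, we keep the original spin structure and split $c_0$ into two copies $c_0^\pm$, one for each adjacent quad, with $X(c_0^\pm)=\pm t$. We say that $X$ has a \emph{source of strength} $t$. The copy $c_0^+$ lies to the right of the segment from $v$ to $u$, and our sign convention is
\begin{equation}\label{eq:contact}
Y_q(V;c_0^\pm,c_0,\dots)=\pm Y_q(V;\dots).
\end{equation}

For two solutions, \eqref{eq:prop} implies that $H(u)-H(v)=X(c)X'(c)$ locally defines a function $H=H[X,X']$ on vertices and faces. Its increments are Riemann sums for $\frac1\pi\im\int FF'dz$. We write $H[X]=H[X,X]$, and $\oint(X,X')$ for the increment of $H[X,X']$ along a counterclockwise contour. Suppose that $X$ is ramified at $u$ and $X'$ at $v$, where $c_0=(v,u)$. Then $XX'$ changes sign across $c_0$, and we get the Cauchy formula of \cite{CIM}:
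\begin{equation}\label{eq:cauchy}
\oint(X,X')=\pm2X(c_0)X'(c_0),
\end{equation}
for a contour around $c_0$. The sign depends only on the choice of branches.

We use three known facts about the square lattice.
\begin{enumerate}
\item[(F1)] \cite[Theorem 3.12]{CS}. If $X$ is a solution in a disc of radius $r\ge C\delta$ and $H[X]$ oscillates there by at most $m$, then at the centre $|F|\le C(m/r)^{1/2}$, and the discrete gradient of $F$ is at most $C(m/r^3)^{1/2}$. Consequently, bounded families of s-holomorphic functions are precompact, their limits are holomorphic, and difference quotients along lattice vectors converge too.
\item[(F2)] There is a full-plane solution $P(\cdot,c_0)$ with a source of strength $1$ at $c_0$, equal to $1/\sqrt2$ at the two neighbours of $c_0^+$ in its quad, and such that
\[
P(c,c_0)=\frac{2\delta}\pi\re\frac{\bar\eta_c\bar\eta_{c_0}}{c-c_0}+o\Big(\frac{\delta}{|c-c_0|}\Big).
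\]
\item[(F3)] For each vertex $v$ and face $u$ there are full-plane solutions $Q_v$ and $Q_u$, ramified only there and covariant under translations. Each is equal to $1$ at the four adjacent corners, up to the choice of sheet. The associated functions $F$ are asymptotic to $e^{i\pi/4}(z-v)^{-1/2}$ and $e^{-i\pi/4}(z-u)^{-1/2}$, respectively.
\end{enumerate}
For (F2) and (F3), see \cite{CHI2} and \cite[Section 5]{CIM}.

\begin{lem}\label{lem:max}
Let $X$ be a solution without sources in a topological disc in $\widehat M$. Assume that $X$ vanishes at a corner adjacent to each ramification point, if there are any. Then $H=H[X]$ attains its extrema on the boundary of the disc.
\end{lem}

\begin{proof}
Since $H(u)\ge H(v)$ for each corner, it suffices to consider a maximum at a face $u$ and a minimum at a vertex. The two cases are dual. Let $X_1,X_2,\dots$ be the values around $u$, and let $u_j$ be the face across the quad containing $X_j$ and $X_{j+1}$. By \eqref{eq:prop},
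\begin{equation}\label{eq:incr}
H(u_j)-H(u)=X_j^2+X_{j+1}^2-2\sqrt2X_jX_{j+1}.
\end{equation}
By antiperiodicity or by the assumption, $X_jX_{j+1}\le0$ for some $j$. At a maximum this forces $X_j=X_{j+1}=0$, and then successively all the values vanish. So the maximum spreads to all neighbours of $u$.
\end{proof}

The lemma applies at cone points, wired vertices and free faces, since the degree plays no role.

\begin{lem}\label{lem:bdry}
Let $X$ be a solution in a half-disc of radius $r\geq C\delta$ on a straight wired or free part of the boundary, and let $H[X]$ oscillate there by at most $m$. Then $|F|^2\le Cm/r$ in the half-disc of radius $r/2$. If $r,m$ are fixed and $\delta\to0$, every limit of $F$ satisfies \textup{(A1)}.
\end{lem}

\begin{proof}
By duality, assume that the boundary is wired, and normalize $H=0$ on it. For an antiperiodic sequence of length four, $\sum X_jX_{j+1}\le2^{-1/2}\sum X_j^2$. Hence \eqref{eq:incr} shows that $H$ is subharmonic on faces, and dually it is superharmonic on vertices.

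A face $u$ at the boundary has three neighbours. Applying the same inequality with $X_4=-X_1$, where $X_1^2=H(u)$, gives
\[
\sum_{j=1}^3(H(u_j)-H(u))+2(\sqrt2-1)(0-H(u))\ge0,
\]
as in \cite{CS}. So $H$ is subharmonic for a random walk absorbed at the boundary. The gambler's ruin estimate gives $|H|\le Cm(y+\delta)/r$ at distance $y$ from the boundary. The bound on $F$ follows from (F1) when $y\ge C\delta$, and from the increments of $H$ otherwise.

Place the boundary on $\R$, with $M$ above it. The solution $X'$ with $F'\equiv1$ takes equal values at the two corners that are identified when a boundary edge is contracted. So $H[X,X']$ is constant along the boundary. In the limit, $\im\int f\,dz$ is continuous up to the boundary and constant there. By reflection, $f$ is real on it.
\end{proof}

\section{The scaling limit up to normalization}\label{sec:limit}

\subsection{One variable}

\begin{prop}\label{pr:one}
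Let $V^\delta\to V$ and $w_i^\delta\to w_i$, all the limit points being distinct and in $M^\circ$. Let $X^\delta$ be solutions in a fixed sector, ramified at $V^\delta$, with sources of strengths $(2\delta/\pi)^{-1/2}t_i^\delta$ at corners $w_i^\delta$. Suppose that $t_i^\delta$ are bounded, and that $F^\delta$ is bounded on some disc $U$ in $M^\circ$ avoiding $V$ and the $w_i$. Then, along a subsequence, $F^\delta$ converges locally uniformly away from $V$, the $w_i$, the boundary and the singular points. The limit is a real admissible spinor $f$, whose only poles have principal parts $t_i\bar\eta_{w_i}/(z-w_i)$, where $t_i=\lim t_i^\delta$.
\end{prop}

\begin{proof}
Remove from $M$ thin collars of the boundary components and small discs around the cone points, the points of $V$ and the $w_i$. Call the remaining compact set $K\supset U$. Assume first that $F^\delta$ is bounded on $K$. We bound $F^\delta$ in each removed region and identify the behaviour of the limit there.

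\emph{Sources.} Subtract the multiple of $P$ that removes the source. By Lemma \ref{lem:max} and (F1), the difference is bounded in the interior of the disc. This gives the stated pole.

\emph{Spins.} Let $c_0=(v,u)$ with $v\in V^\delta$. By \eqref{eq:cauchy} with $Q_u$, the value $X^\delta(c_0)$ is bounded, so we may assume that it tends to some $a\in\R$. The solution $X^\delta-X^\delta(c_0)Q_v$ vanishes at $c_0$, so its function $H$ is bounded by Lemma \ref{lem:max}. By (F1), its limit has the form $a'(z-v)^{-1/2}+O(|z-v|^{1/2})$. Since $\im(a'^2\log(z-v))$ must be single-valued and bounded, $a'=0$. This proves (A2), and also that
\begin{equation}\label{eq:mu}
X^\delta(c_0)\to a,\qquad\text{where }f\sim ae^{i\pi/4}(z-v)^{-1/2}.
\end{equation}

\emph{Cone points and the boundary.} A capped collar is a disc in $\widehat M$. So $H[X^\delta]$ is bounded in the collars and near the cone points, by Lemma \ref{lem:max}. By (F1) and Lemma \ref{lem:bdry}, $|F^\delta|^2\le C/r$ at distance $r\geq C\delta$ from the singular points, and (A1) holds in the limit.

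In a uniformizing coordinate $t$ at a singular point, the limit spinor is therefore $O(|t|^{-1/2})$. At a cone point it is single-valued, because the spin structure extends there, so the singularity is removable. The same holds, after reflection, at a corner where the boundary condition does not change. At an end of a proper free arc, the spinor is $t^{-1/2}$ times a holomorphic function.

\emph{Proper free arcs.} It remains to prove $\tilde f(1)+\tilde f(-1)=0$ for such an arc $I$. Conditions of this kind go back to \cite{Izy}. Let $c_I$ be the corner between the wired vertex and the face bounded by $I$. In the flat picture it appears twice, once at each end of $I$.

Take a small simply connected polygonal neighbourhood of $\bar I$ in $M$. Consider there the Ising model that is free on $I$ and wired on the rest of the boundary. Let $X^0$ be its two-fermion correlation with one fermion at $c_I$; this is the observable of \cite{Smi}. It has a source of strength $1$ at $c_I$. By the proof of Lemma \ref{lem:max}, $H[X^0]$ lies between its values $0$ on the wired part and $1$ on $I$. By Lemma \ref{lem:bdry}, it converges to the harmonic measure of $I$. So $F^0$ has a subsequential limit $\tilde f^0(t)(t^2-1)^{-1/2}dt^{1/2}$, where $\tilde f^0$ is real on $\R$. By Hopf's lemma, $\tilde f^0$ has no zeros in $(-1,1)$.

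The increment of $H[X^\delta,X^0]$ from the wired side to the free side, along a half-circle around an end of $I$, equals the product $X^\delta X^0$ at the corresponding copy of $c_I$. Both functions $F$ are bounded on the half-circle, so this increment tends to $\frac12\tilde f(\pm1)\tilde f^0(\pm1)$. Applied to $H[X^0]$, this gives $\tilde f^0(\pm1)^2=2$, and hence $\tilde f^0(1)=\tilde f^0(-1)$. For $X^\delta$, the two products are opposite, because $X^0$ has a source at $c_I$ and $X^\delta$ does not. This proves (A3).

Finally, suppose that $\max_K|F^\delta|\to\infty$ along a subsequence. Dividing by this maximum and applying the above, we obtain a limit that is non-zero on $K$ and vanishes on $U$. This is impossible.
\end{proof}

\subsection{All fermions at once}

Fix a sector and $V^\delta\to V$, and put $\hat Y_k=(2\delta/\pi)^{-k/2}Y_q(V^\delta;c_1,\dots,c_k)$. Choose disjoint closed discs $U_1,U_2,\dots$ in $M^\circ\setminus V$, and let
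\[
N^\delta=N^\delta(V^\delta)=\max_{k\le d_0}\ \max_{c_i\in U_i}|\hat Y_k|.
\]

\begin{prop}\label{pr:many}
For every $k$, $\hat Y_k=O(N^\delta)$ locally uniformly over distinct points of $M^\circ\setminus V$. If $N^\delta>0$, then along a subsequence $\hat Y/N^\delta$ converges to a non-zero Ward system $\cY$, each corner being replaced by $\frac12(\bar\eta_c\psi+\eta_c\psi^\star)$. The bound and the convergence extend to correlations with disorders and normalized energies, the limits being given by \eqref{eq:fusion}.
\end{prop}

\begin{proof}
We argue by induction on $k$. Let $m^\delta$ be the maximum of $|\hat Y_k|$ over $U_1\times\dots\times U_k$. Take a sequence of configurations converging to distinct points, and shrink the $U_i$ to avoid these points. Starting with every $c_i$ in $U_i$, move the variables to their targets one at a time.

At each step, Proposition \ref{pr:one} applies to the moving variable. Its values on its own disc are bounded by the previous step, and its sources are values of $\hat Y_{k-2}$ by \eqref{eq:contact}. Hence $\hat Y_k=O(m^\delta+N^\delta)$.

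For $k\le d_0$ we have $m^\delta\le N^\delta$. Let $k>d_0$, and suppose that $m^\delta/N^\delta\to\infty$ along a subsequence. By (F1) and Proposition \ref{pr:one}, $\hat Y_k/m^\delta$ has a non-zero subsequential limit. It is antisymmetric and admissible without poles in each variable, so it lies in $\Lambda^k\cK=0$. This contradiction proves the bound. The same two results give subsequential convergence to a Ward system, which is non-zero by the choice of $N^\delta$.

We add disorders and energies one at a time. For a disorder, use \eqref{eq:mu}. For an energy, the function $Y_q(V;c,c_0,\dots)-P(c,c_0)Y_q(V;\dots)$ has no source at $c_0$. After normalization it converges on a circle around $c_0$, hence inside it, by Lemma \ref{lem:max} and (F1).

Evaluate it at the neighbour $c$ of $c_0^+$ that has the same face. On the lattice we get the insertion of $\sigma_e-2^{-1/2}$. In the limit, the regular parts of $\psi\psi$ and $\psi^\star\psi^\star$ vanish on the diagonal by antisymmetry. Since $\bar\eta_c=e^{i\pi/4}\bar\eta_{c_0}$, what is left is
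\[
\frac{2\delta}\pi\cdot\frac14(\bar\eta_c\eta_{c_0}-\eta_c\bar\eta_{c_0})\,\psi\psi^\star=\frac1{\sqrt2}\cdot\frac{2\delta}\pi\cdot\frac i2\psi\psi^\star .\qedhere
\]
\end{proof}

\subsection{Moving the spins}

\begin{prop}\label{pr:move}
For each even $n\ge2$ there are numbers $N_n^\delta>0$ such that, in all sectors and locally uniformly in $V$, $\hat Y_q/N_n^\delta$ converges to a Ward system $\cY_q$ with $\cY_q\otimes\cY_q=\cB_q$.
\end{prop}

\begin{proof}
Let $V'$ be obtained from $V$ by moving $v$ to a neighbour $v'$. Let $u$ be a face adjacent to the edge $vv'$, and put $c_0=(v,u)$ and $c'=(v',u)$. Fix the other fermions away from $v$, and let $X(c)=Y_q(V;c,c_0,\dots)$. Near $v$, this is a solution ramified only at $u$, with
\[
X(c_0)=Y_q(V;\dots),\qquad X(c')=Y_q(V';\dots).
\]
Choose the branches in (F3) so that $\oint(Q_u,Q_v)=\oint(Q_u,Q_{v'})=2$ on a small fixed circle. Comparing $X$ with $Q_u$ in \eqref{eq:cauchy}, we get, with one sign for both formulae,
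\begin{equation}\label{eq:diff}
X(c_0)=\pm\tfrac12\oint(X,Q_v),\qquad X(c')-X(c_0)=\pm\tfrac12\oint(X,Q_{v'}-Q_v).
\end{equation}
By (F1) and (F3), the function $F$ of $Q_{v'}-Q_v$ equals $\frac12(v'-v)e^{i\pi/4}(z-v)^{-3/2}+o(\delta)$ on the circle. Proposition \ref{pr:many} therefore gives
\begin{equation}\label{eq:lip}
\hat Y_k(V')-\hat Y_k(V)=O(\delta N^\delta(V)).
\end{equation}

By Gronwall's inequality, the numbers $N^\delta(V)$ are mutually comparable on compact subsets of the universal cover of the configuration space. Different local choices of the discs $U_i$ give comparable numbers by Proposition \ref{pr:many}. The cover links all the sectors. Since $\E[\sigma_V]>0$, it follows from \eqref{eq:sum} that $N^\delta>0$. Fix a base configuration $V_0$. By \eqref{eq:lip}, along a subsequence $\hat Y/N^\delta(V_0)$ converges on the whole cover to a continuous family $\cY$ of non-zero Ward systems.

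By \eqref{eq:mu} in the second variable and \eqref{eq:b}, the limit of the normalized $X$ is, up to sign,
\[
e^{-i\pi/4}(z-v)^{-1/2}\big(\cY+b\,(z-v)+\dots\big).
\]
So the two expressions in \eqref{eq:diff}, normalized, equal $\pm\cY+o(1)$ and $\pm\frac12\re(b\,(v'-v))+o(\delta)$. The common sign does not depend on the other fermions. It is $+$, because $X(c_0)=Y_q(V;\dots)$ and $\cY\ne0$. As $b$ is continuous in $V$, the family $\cY$ is horizontal.

By Lemma \ref{lem:unique} and Proposition \ref{pr:ward}, $\cY\otimes\cY=C(V)\cB_q$ with $C(V)\ne0$. Both families are horizontal, so $C$ is constant as long as the paths $\rho_j$ vary continuously. By Lemma \ref{lem:gff},
\[
\cY_0(V)^2=C\,\Big\langle\prod_j\sqrt2\,\no{\cos\tfrac12h(v_j)}\Big\rangle_q.
\]
The bosonic correlation here is real-analytic on the cover. It is not identically zero, since its continuations sum to a function that is positive for close pairs. Hence $C$ is the same on the whole cover, and $C>0$.

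Take $V_0$ to consist of close pairs, and define $N_n^\delta$ by
\[
\sum_qY_q(V_0)^2=(N_n^\delta)^2\Big\langle\prod_j\sqrt2\,\no{\cos\tfrac12h(v_j)}\Big\rangle.
\]
With this normalization $C=1$ for every subsequential limit. The limit is continuous and nowhere zero, so it is determined up to one global sign. The high-temperature expansion gives $|\E[\sigma_V\mu_a]|\le\E[\sigma_V]$. Thus $\sum_q\cY_{q,0}(V_0)>0$ by \eqref{eq:sum}, which fixes the sign. So the whole sequence converges.
\end{proof}

\section{Concluding the proofs}\label{sec:end}

It remains to find $N_n^\delta$ and to treat $n=0$. In that case there is no spin to link the sectors, and the partition function of a sector may vanish in the limit.

\subsection{A two-sided inequality}

Let $D$ be a lattice square in $M^\circ$, and let $\E_D^\zeta$ be the Ising measure in $D$ with boundary spins $\zeta$. For vertices $v,v'$ in $D$, and faces $u,u'$ joined by a disorder line in $D$,
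\begin{equation}\label{eq:ineq}
|\E_D^\zeta[\sigma_v\sigma_{v'}]|\le\E_D^+[\sigma_v\sigma_{v'}],\qquad\E_D^\zeta[\mu_u\mu_{u'}]\ge\E_D^+[\mu_u\mu_{u'}].
\end{equation}
The first bound is the Griffiths--Ginibre comparison inequality \cite{Gin}. For the second, the low-temperature expansion gives $\E_D^\zeta[\mu_u\mu_{u'}]=\E^*[\sigma_S\sigma_u\sigma_{u'}]/\E^*[\sigma_S]$. Here $\E^*$ is the dual model with free boundary conditions, and $S$ is the set of points where $\zeta$ changes sign. The bound is then the second Griffiths inequality.

Let $u,u'$ be adjacent to $v,v'$, near the centre of $D$, and let $r=|v-v'|$. By \cite[Theorems 1.1 and 6.3]{CHI2}, both right-hand sides in \eqref{eq:ineq} equal $C_\sigma^2(\delta/r)^{1/4}(1+o(1))$ when $\delta\to0$ and then $r\to0$. By \cite[Theorem 1.2]{CHI2}, the expectation of a normalized energy under $\E_D^+$ converges.

\subsection{Proof of Theorem \ref{th:main}}

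Let $D_1,D_2,\dots$ be small squares, disjoint from each other and from $D$. We define an observable $\cG$ as follows.
\begin{itemize}
\item For $n\ge2$, it is a product of $n/2$ close pairs of unnormalized disorders, each pair joined inside its own square $D_i$.
\item For $n=0$, it is a possibly empty product of factors $\E_{D_i}^+[\varepsilon_i]-\varepsilon_i$, where $\varepsilon_i$ is a normalized energy in $D_i$.
\end{itemize}
Represent $a\in\sH$ by a cycle avoiding all the squares. Given the spins outside the interiors of the squares, $\cG\mu_a$ has non-negative conditional expectation; for the energies this follows from \eqref{eq:ineq}. It is also conditionally independent of the spins inside $D$. Hence \eqref{eq:ineq} gives
\begin{equation}\label{eq:sandwich}
\frac{|\E[\cG\mu_a\sigma_v\sigma_{v'}]|}{\E_D^+[\sigma_v\sigma_{v'}]}\le\E[\cG\mu_a]\le\frac{\E[\cG\mu_a\mu_u\mu_{u'}]}{\E_D^+[\mu_u\mu_{u'}]}.
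\end{equation}

The outer correlations involve $n+2\ge2$ spins and disorders. By Propositions \ref{pr:many} and \ref{pr:move}, the limits
\[
x_a(r)=\lim_{\delta\to0}\frac{r^{1/4}\E[\cG\mu_a\sigma_v\sigma_{v'}]}{N^\delta_{n+2}},\qquad x'_a(r)=\lim_{\delta\to0}\frac{r^{1/4}\E[\cG\mu_a\mu_u\mu_{u'}]}{N^\delta_{n+2}}
\]
exist. Let $\cB_q(\cG,\cG)$ be the value of the $n$-point system $\cB_q$ with the continuum version of $\cG$ inserted in both copies. By \eqref{eq:merge}, the squares of the components of $x(r)$ and of $x'(r)$ in the sector $q$ both tend to $\cB_q(\cG,\cG)$ as $r\to0$. In particular, $\sum_ax_a^2$ and $\sum_ax_a'^2$ have the same finite limit.

By \eqref{eq:sandwich}, $|x_a|\le(1+o(1))x_a'$ for every $a$. Therefore $x_a'-|x_a|\to0$, and \eqref{eq:sandwich} shows that the following limits exist and agree:
\begin{equation}\label{eq:squeeze}
\lim_{\delta\to0}\frac{C_\sigma^2\delta^{1/4}\,\E[\cG\mu_a]}{N^\delta_{n+2}}=\lim_{r\to0}x_a'(r)=\lim_{r\to0}|x_a(r)|.
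\end{equation}
The sum over $a$ of the squares of these limits is $\sum_q\cB_q(\cG,\cG)$.

For $n=0$ and $\cG=1$, this sum is $\cor1=1$. Hence $N_2^\delta\sim C_\sigma^2\delta^{1/4}Z^\delta$. For $n\ge2$ the sum is positive, and it is also the limit of $\sum_a(\E[\cG\mu_a]/N_n^\delta)^2$. Hence $N_{n+2}^\delta\sim C_\sigma^2\delta^{1/4}N_n^\delta$. Thus
\[
N_n^\delta\sim(C_\sigma\delta^{1/8})^nZ^\delta\qquad(n\ge2).
\]
So for $n\ge2$, in each sector, the correlations normalized as in \eqref{eq:conv} converge to $\cY_q(\cO)$, where $\cY_q\otimes\cY_q=\cB_q$.

Now let $n=0$, and fix a sector $q$. By \eqref{eq:merge}, $\cB_q(\emptyset;\cdot)$ is a limit of tensor squares. So it equals $\cY^0\otimes\cY^0$ for some non-zero Ward system $\cY^0$. Apply \eqref{eq:squeeze} and induction on the number of energies. It follows that the correlation of any product of energies in the sector $q$, divided by $Z^\delta$, converges. By \eqref{eq:merge}, the square of the limit is the square of the corresponding value of $\cY^0$.

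At least one of these limits is non-zero, the empty product being allowed. Indeed, by Lemma \ref{lem:unique}, $d$ is even and $\cY^0_d$ spans $\Lambda^d\cK$. This form is not identically zero on $M^{d/2}\times(M^\star)^{d/2}$. If $M$ has boundary, this is because $\Sigma$ is connected. If $M$ is closed, it is because $\cK$ is the sum of two conjugate spaces, one on each component. By holomorphicity, $\cY^0_d(z_1,z_1^\star,\dots,z_{d/2},z_{d/2}^\star)$ is not identically zero either, and it is a non-zero multiple of a correlation of $d/2$ energies.

Proposition \ref{pr:many} now shows that $N^\delta>0$ for small $\delta$. By Lemma \ref{lem:unique}, every subsequential limit of $\hat Y/N^\delta$ is a non-zero multiple of $\cY^0$. The non-zero energy correlation just found shows that $N^\delta/Z^\delta$ stays bounded away from $0$ and $\infty$, and it determines the multiple after division by $Z^\delta$. So $\hat Y/Z^\delta$ converges to $\cY^0$ or to $-\cY^0$, which we denote by $\cY_q$.

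In all cases, Proposition \ref{pr:square} gives
\[
\cY_q(\cO)^2=\cor{\hat\cO}_q .
\]
Passing from sectors back to twists is an orthogonal change of basis. This proves \eqref{eq:conv}, and summing over $q$ proves \eqref{eq:main}. Finally, $\cB_q$ is conformally covariant. The sign of $\cY_q$ was fixed by positivity for $n\geq2$, and by merging two points for $n=0$. So the limits are conformally covariant as well.\qed

\subsection{Proof of Theorem \ref{th:spin}}

Let $y_q(V)$ be the component of $\cY_q(V;\cdot)$ without fermions. Near any $V$, some component of $\cY_q$ is non-zero. So $\cY_q\otimes\cY_q=\cB_q$ shows that $y_q$ is real-analytic. The limits $y_q(\emptyset)$ exist by \eqref{eq:merge} and continuity, and $y_q(\emptyset)^2=\cor1_q$.

By \eqref{eq:sum}, the left-hand side of \eqref{eq:spin} divided by $Z^\delta$ tends to $2^{-p}\sum_qy_q(V)$. Take $\cG=1$ and $a=0$ in \eqref{eq:squeeze}. Since $x_0\geq0$, we get $1/Z^\delta\to2^{-p}\sum_qy_q(\emptyset)$. This proves \eqref{eq:spin}.

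Suppose that $\pa M$ is non-empty and wired, and let $f$ be a real admissible spinor without poles. The form $f^2dz$ is non-negative along $\pa M$, and by (A2) its integrals over small clockwise circles around $V$ are non-negative. The total is zero, so $f=0$. Thus $d=0$, and $y_q(V)$ never vanishes by Lemma \ref{lem:unique}.

Suppose that $M$ is closed. By \eqref{eq:B} and Lemma \ref{lem:gff}, $y_q(V)^2$ is the bracket in \eqref{eq:closed} times a positive constant independent of $q$ and $n$. So the zeros of $y_q$ are among those of the holomorphic function $\theta[q](\frac12\sum s_j\cU(v_j))$, for any fixed $s$ with $\sum s_j=0$. This function is not identically zero. Indeed, its continuations give all the characteristics, and it tends to $\theta[q](0)$ when points with opposite signs merge in pairs, while some theta constant is non-zero. The complement of its zero set is therefore connected.

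In both cases, $y_q$ does not change sign on the universal cover, which links all the sectors. Since $\sum_qy_q\ge0$, all the $y_q$ are non-negative, and \eqref{eq:closed} follows.

Finally, the signed partition functions satisfy $Y_q(\emptyset)/Z^\delta\to\pm y_q(\emptyset)$. By \eqref{eq:sum}, these limits add up to $\sum_qy_q(\emptyset)$. When all the $y_q(\emptyset)$ are non-negative, every sign is therefore $+$. On a closed surface the limits are thus proportional to $|\theta[q](0)|$.\qed

\end{document}
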